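\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A family of strongly regular graphs with subpolynomial clique and independence numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eigenvalues of a strongly regular graph with $v$ vertices and valency about $v/2$ control the edges between sets of more than $\sqrt v$ vertices. The Paley graphs of prime order are conjectured to look random far below this threshold, but it appears to have been open whether any family of strongly regular graphs does. We show that such families exist. For every large power $v$ of $4$, there is a strongly regular graph on $v$ vertices in which all cliques and independent sets have fewer than $2^{9(\log_2v)^{2/3}}$ vertices. For every $\epsilon>0$, there are strongly regular graphs satisfying the estimate of the Paley graph conjecture for all sets of size at least $v^\epsilon$. There are also real equiangular tight frames of more than $2M$ vectors in $\mathbb{R}^M$ with the restricted isometry property of order $M^{0.51}$, beyond the square-root bottleneck. The graphs arise by gluing many small graphs along partitions, with randomly chosen bijections between the classes.
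\end{abstract}

\section{Introduction} \label{sec1}

A $k$-regular graph on $v$ vertices is {\em strongly regular} with parameters $(v,k,\lambda,\mu)$ if two distinct vertices have $\lambda$ or $\mu$ common neighbours, according to whether they are adjacent or not \cite{BvM}. A set of vertices is {\em homogeneous} if it is a clique or an independent set. The {\em sign matrix} $H$ of a graph has entry $-1$ at the pairs of adjacent vertices and entry $1$ elsewhere, including on the diagonal. The {\em bias} of two nonempty vertex sets $S$ and $T$ is the absolute value of the average of $H$ over $S\times T$.

Erd\H{o}s \cite{Er} showed that a typical graph has no homogeneous set of more than $2\log_2v$ vertices. Strongly regular graphs of valency about $v/2$ are the standard examples of graphs that resemble random ones, but their eigenvalues only bound homogeneous sets by $O(\sqrt v)$. This order is attained by the symplectic and affine polar graphs over $\F_2$ and by the Paley graphs of square order. The Paley graphs of prime order $p$ are expected to do much better. The {\em Paley graph conjecture} (see \cite{CG}) asserts that for every $\epsilon>0$ there is a $\delta>0$ such that, for large $p$, any two sets of size at least $p^\epsilon$ have bias at most $p^{-\delta}$. However, the best bound we know for their clique number is $\sqrt{p/2}+1$, due to Hanson and Petridis \cite{HP}. This leaves the problem whether there is any infinite family of strongly regular graphs whose homogeneous sets have size $v^{o(1)}$. To our knowledge, no such family was known.

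The same barrier occurs in frame theory. A real {\em equiangular tight frame} is an $M\times N$ matrix $\Phi$ with unit columns, such that $\Phi\Phi^\top=\frac NM I$ and all inner products of distinct columns have the same absolute value. It has the {\em restricted isometry property} of order $K$ with constant $\eta$ if $\big|\|\Phi x\|^2-\|x\|^2\big|\le\eta\|x\|^2$ for all $x$ with at most $K$ nonzero entries. For $N\ge2M$, the size of the inner products only yields orders $K=O(\sqrt M)$. Bandeira, Fickus, Mixon and Wong \cite{BFMW} proposed equiangular tight frames as candidates for passing this {\em square-root bottleneck}, and conjectured that the Paley frames pass it. This has been proved under unproven hypotheses on character sums \cite{BMM,Sa}, while the Steiner and McFarland frames are known to fail \cite{BFMW,JMF}. Random matrices and the explicit matrices of Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK} pass the bottleneck, but they are not equiangular. We know of no earlier unconditional proof that equiangular tight frames with $N\ge2M$ can reach an order $M^{1/2+c}$ with fixed $c>0$.

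We answer both existence questions positively. For every sufficiently large power $v$ of $4$, we obtain strongly regular graphs with each of the parameter sets
\begin{equation} \label{par}
\Big(v,\ \frac{v+\sqrt v}{2},\ \frac{v+2\sqrt v}{4},\ \frac{v+2\sqrt v}{4}\Big)\qquad\mbox{and}\qquad\Big(v-1,\ \frac v2,\ \frac v4,\ \frac v4\Big)
\end{equation}
whose homogeneous sets have fewer than $2^{9(\log_2v)^{2/3}}$ vertices (Theorem \ref{theo5.1}). For each fixed $\epsilon$, other members of the family satisfy the estimate of the Paley graph conjecture with $\delta=\epsilon^2/80$ (Theorem \ref{theo5.2}). A third choice gives equiangular tight frames with $N>2M$ and the restricted isometry property of order $M^{0.51}$, with a constant tending to $0$ (Theorem \ref{theo5.3}). The proofs are probabilistic, and they do not apply to the Paley graphs themselves.

Our starting point is the stacking construction that De Bruyn, Evans, Goryainov and Koolen \cite{DEGK} used to find Neumaier graphs with five eigenvalues. They take three graphs, each carrying two partitions, and join classes of different graphs completely, as prescribed by bijections between the partitions. The parameters of the result do not depend on which admissible bijections are used. For strongly regular graphs, gluing of this kind goes back to Wallis \cite{Wa}, Fon-Der-Flaass \cite{FDF} and Muzychuk \cite{Mu}, and Cameron and Stark \cite{CS} made random choices in it to obtain existentially closed graphs. Building matrices out of the rank one blocks formed by the rows of a Hadamard matrix is due to Kharaghani \cite{Kh}.

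When each partition serves for a single other piece, as in \cite{DEGK} and in the first construction of \cite{FDF}, the number of pieces is limited by the number of partitions. In the latter construction this forces independent sets of size at least $\sqrt v$. We instead let each partition serve for very many pieces, so that the pieces can have size $v^{o(1)}$. The main point is to arrange that a vertex of any large set typically meets any other large set through many different partitions. Random bijections then remove the bias.

Section \ref{sec2} describes the construction in terms of an abstract gluing pattern. In Section \ref{sec3}, we obtain a suitable pattern from the multiplication of a finite field. The bijections are chosen in Section \ref{sec4}, which results in one general estimate for the bias. In Section \ref{sec5}, we derive the three theorems from this estimate.

\section{A new family of strongly regular graphs} \label{sec2}

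Let $m$ and $\nu$ be positive integers with $v:=m^2\nu>4$. Let $C$ be a set of $m$ {\em colours}, with a map $c\mapsto c^*$ satisfying $c^{**}=c$ and a distinguished colour $0=0^*$. Let $\I$ be a set of size $m\nu$. A {\em gluing pattern} consists of maps $\chi:\I\times\I\to C$ and $\sigma:\I\times\I\to\{1,-1\}$ with the following properties.
\begin{enumerate}
\item[(P1)] For all $i,j\in\I$, we have $\chi(j,i)=\chi(i,j)^*$, $\sigma(j,i)=\sigma(i,j)$ and $\sigma(i,i)=1$.
\item[(P2)] For all $i,i'\in\I$ and $c\in C$, the sum of $\sigma(i,j)\sigma(i',j)$ over all $j$ with $\chi(i,j)=\chi(i',j)=c$ equals $\nu$ if $i=i'$, and $0$ otherwise.
\item[(P3)] For all $i\in\I$, the sum of $\sigma(i,j)$ over all $j$ with $\chi(i,j)=0$ equals $-\sqrt\nu$.
\end{enumerate}

Take mutually disjoint sets $V_i$, $i\in\I$, of size $m$. We call them {\em layers} and denote their union by $V$, so $|V|=v$. For each $i$, let $h_i$ be a Hadamard matrix with rows indexed by $C$ and columns indexed by $V_i$. For $u\in V_i$ and $w\in V_j$, where $i=j$ is allowed, put
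\begin{equation} \label{defH}
H(u,w):=\sigma(i,j)\;h_i(\chi(i,j),u)\;h_j(\chi(j,i),w).
\end{equation}
We also write $\chi(u,w)$ for $\chi(i,j)$.

In terms of graphs, this means the following. The signs in row $c$ of $h_i$ split $V_i$ into two classes, one of which may be empty. Denote this partition by $\mathcal P_{i,c}$. In the graph with sign matrix $H$, each class of $\mathcal P_{i,\chi(i,j)}$ is joined completely to one class of $\mathcal P_{j,\chi(j,i)}$ and not at all to the other. Multiplying row $c$ of $h_i$ by $-1$ keeps all partitions, but changes this bijection for every $j\ne i$ with $\chi(i,j)=c$.

A {\em switching} of $H$ is a matrix $DHD$, where $D$ is diagonal with diagonal entries $\pm1$.

\begin{theorem} \label{theo2.1}
For every gluing pattern and every choice of the matrices $h_i$, the following hold.
\begin{enumerate}
\item[$(i)$] $H$ is symmetric, its diagonal entries are $1$, and $H^2=vI$.
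\item[$(ii)$] Some switching of $H$ is the sign matrix of a strongly regular graph with the first parameter set in \eqref{par}.
\item[$(iii)$] Some switching of $H$, with one row and the corresponding column removed, is the sign matrix of a strongly regular graph with the second parameter set in \eqref{par}.
\item[$(iv)$] With $M:=(v-\sqrt v)/2$, there is an $M\times v$ equiangular tight frame $\Phi$ such that $\Phi^\top\Phi=(\sqrt v\,I-H)/(\sqrt v-1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) The first two claims follow from (P1). Let $u\in V_i$ and $u'\in V_{i'}$. The rows $\chi(j,i)$ and $\chi(j,i')$ of $h_j$ have inner product $m$ if $\chi(i,j)=\chi(i',j)$, and are orthogonal otherwise. Hence
\[
\sum_{w\in V}H(u,w)H(u',w)=m\sum_{c\in C}h_i(c,u)h_{i'}(c,u')\sum_{j:\ \chi(i,j)=\chi(i',j)=c}\sigma(i,j)\sigma(i',j).
\]
By (P2), this vanishes for $i\ne i'$. For $i=i'$, it is $m\nu$ times the inner product of the columns $u$ and $u'$ of $h_i$. So it equals $v$ if $u=u'$, and $0$ otherwise.

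\medskip (ii) Put $d(u):=h_i(0,u)$ for $u\in V_i$. By the orthogonality of the rows of each $h_j$ and by (P3),
\[
\sum_{w\in V}H(u,w)d(w)=m\,h_i(0,u)\sum_{j:\ \chi(i,j)=0}\sigma(i,j)=-\sqrt v\,d(u).
\]
So, with $D:=\operatorname{diag}(d)$, the matrix $DHD$ has constant row sum $-\sqrt v$. Let $J$ be the all-ones matrix. Then $A:=(J-DHD)/2$ is an adjacency matrix with $A^2=\frac v4I+\frac{v+2\sqrt v}{4}J$, which gives the claim.

\medskip (iii) Fix $u_0\in V$ and switch by the signs $H(u_0,u)$, $u\in V$. Row and column $u_0$ then consist of ones. By orthogonality, every other row has $v/2$ entries $-1$, and any two of these rows have $v/4$ such entries in common. Now remove $u_0$.

\medskip (iv) The matrix $H$ has eigenvalues $\pm\sqrt v$ and trace $v$, so $-\sqrt v$ has multiplicity $M$. Therefore $(\sqrt v\,I-H)/(\sqrt v-1)$ is $v/M$ times an orthogonal projection of rank $M$. Its diagonal entries are $1$, and its other entries are $\pm1/(\sqrt v-1)$. Any $M\times v$ matrix $\Phi$ with this Gram matrix is as required.
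\end{proof}

\section{Treatment of the gluing pattern} \label{sec3}

In this section and the next, $n$ is an even positive integer, and $b\ge1$ and $r,s\ge2$ are integers such that
\begin{equation} \label{cond}
b\le\frac n2-2\qquad\mbox{and}\qquad brs\ge(r+s)n+2 .
\end{equation}
Put $q:=2^{n/2}$ and $F:=\F_{q^2}$, and write $\bar z:=z^q$ for $z\in F$. Let $\Tr$ and $\tr$ be the absolute traces of $F$ and $\F_q$, so that $\Tr(z)=\tr(z+\bar z)=\Tr(\bar z)$. All linear algebra in this section is over $\F_2$.

\begin{lemma} \label{lem3.1}
There is a linear map $L:F\to\F_2^b$ with the following properties.
\begin{enumerate}
\item[$(a)$] Some $z_0\in F$ satisfies $L(z_0)=L(\bar z_0)=0$ and $\Tr(z_0)=1$.
\item[$(b)$] For all linearly independent $z_1,\ldots,z_s\in F$, the subspace
\[ \{d\in F: L(z_1d)=\cdots=L(z_sd)=0\} \]
has dimension less than $rs$.
\end{enumerate}
\end{lemma}
\begin{proof}
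Choose $\gamma_1,\ldots,\gamma_b\in F$ independently and uniformly at random, and put $L(z):=(\Tr(\gamma_1z),\ldots,\Tr(\gamma_bz))$. Then $L$ is uniformly distributed over all linear maps from $F$ to $\F_2^b$.

Suppose that (a) fails. Then $\Tr$ is a linear combination of the functionals $z\mapsto\Tr(\gamma_lz)$ and $z\mapsto\Tr(\gamma_l\bar z)=\Tr(\bar\gamma_lz)$. So $1=\sum_l(a_l\gamma_l+a_l'\bar\gamma_l)$ for some $a,a'\in\F_2^b$, not both zero. For fixed $a$ and $a'$, the right-hand side is uniformly distributed on $F$ if $a\ne a'$, and on $\F_q$ if $a=a'\ne0$. Hence (a) fails with probability at most $4^b/q^2+2^b/q\le5/16$.

Suppose that (b) fails for $z_1,\ldots,z_s$. Let $W$ be their span and let $U$ be the subspace in (b), so $|U|\ge2^{rs}$. We choose $d_1,\ldots,d_r\in U$ such that the $rs$ products $z_ld_k$ are linearly independent. Assume that $d_1,\ldots,d_k$ have been chosen, where $0\le k<r$, and put $Z:=Wd_1+\cdots+Wd_k$. The number of $d\in F$ such that $zd\in Z$ for some nonzero $z\in W$ is at most $(2^s-1)2^{ks}<2^{rs}$. Take for $d_{k+1}$ any other element of $U$. Then $Wd_{k+1}$ has dimension $s$ and meets $Z$ trivially, as needed.

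So if (b) fails, then $L$ vanishes on $rs$ independent products $z_ld_k$. For a fixed tuple $(z_1,\ldots,z_s,d_1,\ldots,d_r)$ with independent products, this has probability $2^{-brs}$. There are at most $2^{(r+s)n}$ tuples. By \eqref{cond}, (b) fails with probability at most $1/4$. Since $5/16+1/4<1$, the lemma follows.
\end{proof}

\medskip Fix such a map $L$. Put $C:=\F_2^b\times\F_2^b$, with $(c_1,c_2)^*:=(c_2,c_1)$ and with the zero vector as distinguished colour. Define the linear map $\Lambda:F\to C$ by $\Lambda(z):=(L(z),L(\bar z))$, and note that $\Lambda(\bar z)=\Lambda(z)^*$. Put $\I:=F\times C$. For $i=(y,x)$ and $j=(\eta,\xi)$ in $\I$, define
\[
\chi(i,j):=x+\xi^*+\Lambda(y\bar\eta),\qquad\sigma(i,j):=(-1)^{\tr((y+\eta)(\bar y+\bar\eta))}.
\]
Underlying this definition is the familiar fact that the multiplication table of a finite field is a generalized Hadamard matrix over its additive group.

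\begin{proposition} \label{prop3.2}
The maps $\chi$ and $\sigma$ form a gluing pattern with $m=4^b$ and $\nu=2^n$. In particular, $v=2^{n+4b}$.
\end{proposition}
\begin{proof}
Property (P1) is immediate from $\Lambda(\bar z)=\Lambda(z)^*$. For the other two properties, observe that for given $i$, $c$ and $\eta$, there is exactly one $\xi$ with $\chi(i,(\eta,\xi))=c$.

For (P2), this observation settles the case $i=i'$. Let $i=(y,x)$ and $i'=(y',x')$ be distinct. For $j=(\eta,\xi)$, the equality $\chi(i,j)=\chi(i',j)$ is equivalent to $\Lambda(z)=x+x'$, where $z:=(y+y')\bar\eta$. If $y=y'$, this never holds. If $y\ne y'$, then $z$ runs through $F$ as $\eta$ does, and
\[
\sigma(i,j)\sigma(i',j)=(-1)^{\tr(y\bar y+y'\bar y')}(-1)^{\Tr(z)}.
\]
Up to sign, the sum in (P2) is therefore the sum of $(-1)^{\Tr(z)}$ over all $z$ with $\Lambda(z)=x+x'$. By Lemma \ref{lem3.1}(a), the translation $z\mapsto z+z_0$ preserves the range of summation and negates every term. So the sum is $0$.

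For (P3), note that $z\mapsto z\bar z$ takes each nonzero value in $\F_q$ exactly $q+1$ times. The sum in (P3) is thus $\sum_{z\in F}(-1)^{\tr(z\bar z)}=1-(q+1)=-q$.
\end{proof}

\medskip The next proposition shows that many colours occur between any two large sets. Its proof uses the convexity argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

\begin{proposition} \label{prop3.3}
Let $S,T\subseteq V$ have size at least $t\ge1$. Choose $u\in S$ and $w,w'\in T$ independently and uniformly at random. Then
\[
\Pr[\chi(u,w)=\chi(u,w')]\le\big(2^{4b+rs}/t\big)^{1/(s+1)}.
\]
\end{proposition}
\begin{proof}
Put $p:=2^{4b}/t$. Let $(y,x)$, $(\eta,\xi)$ and $(\eta',\xi')$ be the indices of the layers containing $u$, $w$ and $w'$. Put $d:=\bar\eta+\bar\eta'$ and $e:=(\xi+\xi')^*$. The event in question is $\Lambda(yd)=e$, and the pair $(d,e)$ is independent of $y$. Every element of $F$ is the first coordinate of $m$ layers, which together contain $m^2=2^{4b}$ vertices. So each of $y$ and $\eta$ takes any given value with probability at most $p$. By conditioning on $\eta'$, we see that the same holds for $d$.

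Let $\pi$ be the probability to be bounded. Let $y_0,\ldots,y_s$ be independent copies of $y$, also independent of $(d,e)$, and put $z_l:=y_l+y_0$. Jensen's inequality, applied to the conditional probability given $(d,e)$, yields
\[
\pi^{s+1}\le\Pr[\Lambda(y_0d)=\cdots=\Lambda(y_sd)=e]\le\Pr[L(z_1d)=\cdots=L(z_sd)=0].
\]
The element $z_l$ lies in the span of $z_1,\ldots,z_{l-1}$ with probability at most $2^{l-1}p$. So $z_1,\ldots,z_s$ are linearly dependent with probability at most $2^sp$. If they are independent, then by Lemma \ref{lem3.1}(b) at most $2^{rs-1}$ values of $d$ satisfy the last condition. Hence $\pi^{s+1}\le(2^s+2^{rs-1})p\le2^{rs}p$.
\end{proof}

\section{Treatment of the bijections} \label{sec4}

We keep the gluing pattern of Section \ref{sec3}. For each $i\in\I$, fix a Hadamard matrix $h_i^0$ of order $m=4^b$, for instance the Sylvester matrix. For signs $\varepsilon_i(c)\in\{1,-1\}$, put $h_i(c,u):=\varepsilon_i(c)h_i^0(c,u)$, and let $H$ be given by \eqref{defH}. Theorem \ref{theo2.1} applies for every choice of these signs.

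We first control small configurations, and then pass to arbitrary sets by the usual device of sampling. A {\em sample of length $k$} consists of vertices $u_1,\ldots,u_k,w_1,\ldots,w_k$ and signs $f_1,\ldots,f_k,g_1,\ldots,g_k$. It is {\em separated} if $u_1,\ldots,u_k$ lie in $k$ distinct layers, none of which contains any $w_l$. To a sample we attach the numbers
\[
X:=\sum_{a,l=1}^kf_ag_lH(u_a,w_l),\qquad R:=\big|\{(a,l,l'):\chi(u_a,w_l)=\chi(u_a,w_{l'})\}\big|.
\]
Note that $R$ does not depend on the signs $\varepsilon_i(c)$.

\begin{lemma} \label{lem4.1}
The signs $\varepsilon_i(c)$ can be chosen such that, for every $k\ge1$, every separated sample of length $k$ satisfies $|X|\le\sqrt{6kR\ln(2v)}$.
\end{lemma}
\begin{proof}
Choose the signs independently and uniformly at random. Fix a separated sample, and let $V_{i_a}$ be the layer containing $u_a$. Condition on all signs $\varepsilon_j(c)$ with $j\notin\{i_1,\ldots,i_k\}$. These include all signs belonging to the layers of the $w_l$. By \eqref{defH}, the term $f_ag_lH(u_a,w_l)$ is then a fixed sign times $\varepsilon_{i_a}(\chi(u_a,w_l))$. Thus
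\[
X=\sum_{a=1}^k\sum_{c\in C}n_{a,c}\,\varepsilon_{i_a}(c)
\]
for fixed integers $n_{a,c}$ with $|n_{a,c}|\le|\{l:\chi(u_a,w_l)=c\}|$. It follows that $\sum n_{a,c}^2\le R$. As the $i_a$ are distinct, the signs in this sum are independent. Hoeffding's inequality \cite{Ho} gives $\Pr[|X|>\tau]\le2\exp(-\tau^2/(2R))$ for every $\tau>0$.

So the sample violates the stated bound with probability at most $2(2v)^{-3k}$. There are $(2v)^{2k}$ samples of length $k$, and $\sum_{k\ge1}2(2v)^{-k}=2/(2v-1)<1$.
\end{proof}

\medskip For nonempty $S,T\subseteq V$, define
\[
\beta(S,T):=\max_{f,g}\ \frac{1}{|S||T|}\,\Big|\sum_{u\in S}\sum_{w\in T}f(u)g(w)H(u,w)\Big|,
\]
where the maximum is over all $f:S\to\{1,-1\}$ and $g:T\to\{1,-1\}$. This number does not change under switching. It is therefore an upper bound for the bias of $S$ and $T$ in each of the graphs of Theorem \ref{theo2.1}.

\begin{theorem} \label{theo4.2}
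Suppose that \eqref{cond} holds, and choose the signs as in Lemma \ref{lem4.1}. Then all $S,T\subseteq V$ of size at least $t\ge1$ satisfy
\[
\beta(S,T)\le4\sqrt{\ln(2v)}\,\big(2^{4b+rs}/t\big)^{1/(2s+2)}.
\]
\end{theorem}
\begin{proof}
Put $p:=2^{4b}/t$ and $\delta:=(2^{rs}p)^{1/(s+1)}$. We have to show that $\beta(S,T)\le4\sqrt{\delta\ln(2v)}$, and may assume that $\delta\le1$. Put $k:=\lceil1/\delta\rceil\le2/\delta$, and let $f$ and $g$ attain the maximum in the definition of $\beta(S,T)$.

Choose $u_1,\ldots,u_k\in S$ and $w_1,\ldots,w_k\in T$ independently and uniformly at random, and put $f_a:=f(u_a)$ and $g_l:=g(w_l)$. For this random sample, we have $|\mathbb E X|=k^2\beta(S,T)$. Distinguishing the triples with $l=l'$ from the others and using Proposition \ref{prop3.3}, we find that $\mathbb E R\le k^2+k^3\delta\le2k^3\delta$.

Each chosen vertex lies in a given layer with probability at most $m/t\le p$. Since $r,s\ge2$, the probability that the sample is not separated is at most
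\[
\Big(\binom k2+k^2\Big)p\le2k^2p\le8\cdot2^{-rs}\delta^{s-1}\le\frac\delta2 .
\]
For such samples we use $|X|\le k^2$, and for the others we use Lemma \ref{lem4.1}. By the concavity of the square root,
\[
k^2\beta(S,T)\le\mathbb E|X|\le\frac{k^2\delta}2+\sqrt{6k\ln(2v)\,\mathbb ER}\le k^2\Big(\frac\delta2+\sqrt{12\,\delta\ln(2v)}\Big).
\]
The claim follows, because $\delta\le\sqrt{\delta\ln(2v)}$ and $\frac12+\sqrt{12}<4$.
\end{proof}

\section{Determination of the bounds for the graphs and the frames} \label{sec5}

Let $v=2^\ell$ with $\ell$ even. Once $b$ is chosen, we put $n:=\ell-4b$, which is again even. The first condition in \eqref{cond} then reads $6b+4\le\ell$. If $r=s$, the second condition holds whenever $bs\ge2\ell$.

\begin{theorem} \label{theo5.1}
Let $v=2^\ell$ be a sufficiently large power of $4$. For each of the parameter sets \eqref{par}, there is a strongly regular graph in which any two sets of size at least $2^{9\ell^{2/3}}$ have bias at most $2^{-\ell^{1/3}/5}$. In particular, all its cliques and independent sets have fewer than $2^{9\ell^{2/3}}$ vertices.
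\end{theorem}
\begin{proof}
Take $b:=\lceil\ell^{2/3}\rceil$ and $r:=s:=\lceil2\ell^{1/3}\rceil$. Then \eqref{cond} holds for large $\ell$. We have $4b+rs=8\ell^{2/3}+O(\ell^{1/3})$ and $2s+2=4\ell^{1/3}+O(1)$. For $t=2^{9\ell^{2/3}}$, the bound of Theorem \ref{theo4.2} is thus $O(\sqrt\ell\,2^{-\ell^{1/3}/4})$, which is below $2^{-\ell^{1/3}/5}$ for large $\ell$. The graphs are those of Theorem \ref{theo2.1}(ii) and (iii).

If $S$ is homogeneous, then the bias of $S$ with itself is at least $1-2/|S|$. This gives the last claim.
\end{proof}

\begin{theorem} \label{theo5.2}
Let $0<\epsilon<1$, and let $v$ be a power of $4$ that is sufficiently large in terms of $\epsilon$. For each of the parameter sets \eqref{par}, there is a strongly regular graph in which any two sets of size at least $v^\epsilon$ have bias at most $v^{-\epsilon^2/80}$.
\end{theorem}
\begin{proof}
Take $b:=\lceil\epsilon\ell/8\rceil$ and $r:=s:=\lceil16/\epsilon\rceil$. Then \eqref{cond} holds for large $\ell$. For $t=v^\epsilon$, we have $2^{4b+rs}/t\le2^{4+s^2}v^{-\epsilon/2}$. Since $s+1\le18/\epsilon$, the bound of Theorem \ref{theo4.2} is $O(\sqrt\ell\,v^{-\epsilon^2/72})$, with an implied constant depending on $\epsilon$ only.
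\end{proof}

\medskip In the last proof, we pass from sets to vectors by a standard decomposition, as in the use of the flat restricted isometry property in \cite{BDFKK}.

\begin{theorem} \label{theo5.3}
Let $\eta>0$, and let $v$ be a power of $4$ that is sufficiently large in terms of $\eta$. Put $M:=(v-\sqrt v)/2$. Then there is a real $M\times v$ equiangular tight frame having the restricted isometry property of order $\lfloor v^{0.51}\rfloor$ with constant $\eta$.
\end{theorem}
\begin{proof}
Take $s:=10$, $r:=1000$ and $b:=\lceil0.072\,\ell\rceil$. Then $brs\ge720\,\ell$ and $(r+s)n\le719.12\,\ell$, so \eqref{cond} holds for large $\ell$. Let $H$ be as in Theorem \ref{theo4.2} and put $K:=\lfloor v^{0.51}\rfloor$.

Let $S$ and $T$ be nonempty sets of size at most $K$, and put $t:=\min(|S|,|T|)$. Then $t^{-1/22}\sqrt{|S||T|}\le t^{10/22}K^{1/2}\le K^{21/22}$. As $2^{4b+rs}=O(v^{0.288})$, Theorem \ref{theo4.2} shows that
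\begin{equation} \label{flat}
\beta(S,T)\,|S||T|\le\theta\sqrt{|S||T|},
\end{equation}
where $\theta$ does not depend on $S$ and $T$ and satisfies
\[
\theta=O\big(\sqrt\ell\;v^{(0.288+21\cdot0.51)/22}\big)=O\big(\sqrt\ell\;v^{1/2-1/11000}\big).
\]

Now let $x\in\mathbb R^V$ have at most $K$ nonzero entries. Let $x_1\ge\cdots\ge x_K\ge0$ be the $K$ largest absolute values of its entries. For $\tau>0$, put $S_\tau:=\{u:|x(u)|>\tau\}$. Then $x(u)=\operatorname{sign}(x(u))\int_0^\infty1_{S_\tau}(u)\,d\tau$. By \eqref{flat} and the Cauchy--Schwarz inequality,
\[
|x^\top Hx|\le\theta\Big(\int_0^\infty\!\sqrt{|S_\tau|}\,d\tau\Big)^2=\theta\Big(\sum_{k=1}^Kx_k\big(\sqrt k-\sqrt{k-1}\big)\Big)^2\le\theta(1+\ln K)\|x\|^2,
\]
where we used $\sqrt k-\sqrt{k-1}\le1/\sqrt k$. For the frame $\Phi$ of Theorem \ref{theo2.1}(iv), we conclude that
\[
\big|\|\Phi x\|^2-\|x\|^2\big|=\frac{|x^\top(I-H)x|}{\sqrt v-1}\le\frac{1+\theta(1+\ln K)}{\sqrt v-1}\,\|x\|^2 .
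\]
The last fraction tends to $0$ as $v\to\infty$.
\end{proof}

\medskip\noindent\textbf{Remark.} Each class of the partition $\mathcal P_{i,\chi(i,i)}$ is an independent set in the graph with sign matrix $H$. So this graph has an independent set of size at least $4^b/2$, and a switching retains one of at least half that size. For the graphs of Theorem \ref{theo5.1}, the exponent $2/3$ is therefore exact. For the same reason, the family in Theorem \ref{theo5.2} depends on $\epsilon$, whereas the Paley graph conjecture concerns one family for all $\epsilon$. We do not know whether there are infinitely many strongly regular graphs whose homogeneous sets have size $(\log v)^{O(1)}$.

\end{document}
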